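\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{Que}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\mA}{\mathcal A}
\newcommand{\mB}{\mathcal B}
\newcommand{\mG}{\mathcal G}
\newcommand{\mT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Exp}{Exp}

\begin{document}

\title[Maximal functions on symmetric spaces]{Dimension-free estimates and high-dimensional limits for maximal functions on symmetric spaces of arbitrary rank}
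\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a $d$-dimensional Riemannian symmetric space of noncompact type with its Killing metric. We prove that for every $p\in(1,\infty)$ the centered Hardy--Littlewood maximal operator is bounded on $L^p(X)$ by a constant depending only on $p$. This extends Stein's dimension-free theorem to symmetric spaces of arbitrary rank. Moreover, the operator norm lies between $\frac p{p-1}$ and $\frac p{p-1}+C_pd^{-\alpha_p}$, with $\alpha_p>0$.

We compare ball averages with the heat semigroup, following a strategy introduced on $\R^d$ by Ciccone and Wr\'obel. Thin-shell concentration makes the two multiplier symbols uniformly close, and a transference principle converts this into a maximal inequality. In the presence of curvature two further inputs are needed: decay of arbitrary order for the symbols of slightly smoothed balls, and a spectral bound for large balls which is uniform over all semisimple groups.
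\end{abstract}

\maketitle

\section{Introduction}

Let $X=G/K$ be a Riemannian symmetric space of noncompact type and dimension $d$. We do not assume that $X$ is irreducible. Examples include the hyperbolic spaces and their Cartesian powers, the spaces $SL_n(\R)/SO(n)$, and the Siegel upper half-spaces. We give $X$ the metric induced by one half of the Killing form, so that its Ricci curvature equals $-1$. The factor $1/2$ has no effect on maximal operators. In particular, for irreducible $X$ our results cover every invariant metric.

Write $V(r)$ for the volume of a geodesic ball $B(x,r)$ and $\Delta\le0$ for the Laplace--Beltrami operator. We study the ball averages and the heat semigroup at the matching time,
\[
\mB_rf(x)=\frac1{V(r)}\int_{B(x,r)}f(y)\dd y,\qquad \mG_rf=e^{r^2\Delta/(2d)}f,\qquad r>0.
\]
For a family of operators $\mA_r$ we put $\mA_*f=\sup_r|\mA_rf|$, where $r$ runs over all radii for which the family is defined. The norm of $\mA_*$ on $L^p(X)$ is denoted by $\|\mA_*\|_{L^p(X)}$. Since $e^{t\Delta}$ is a symmetric diffusion semigroup, the theorems of Rota and Doob give
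\begin{equation}\label{eq:doob}
\|\mG_*\|_{L^p(X)}\le\frac p{p-1},\qquad p\in(1,\infty),
\end{equation}
see \cite[Chapter IV]{StT}. Our main result says that in high dimensions the two families are close in the maximal sense, whatever the group and its rank.

\begin{thm}\label{thm:main}
For every $p\in(1,\infty)$ there are $C_p,\alpha_p>0$, depending only on $p$, such that every symmetric space $X$ as above satisfies
\[
\|(\mB-\mG)_*\|_{L^p(X)}\le C_pd^{-\alpha_p}.
\]
\end{thm}

\begin{corollary}\label{cor:main}
For every $p\in(1,\infty)$ and every $X$ as above,
\[
\frac p{p-1}\le\|\mB_*\|_{L^p(X)}\le\frac p{p-1}+C_pd^{-\alpha_p}.
\]
In particular $\sup_X\|\mB_*\|_{L^p(X)}<\infty$, and $\|\mB_*\|_{L^p(X)}\to p/(p-1)$ as $\dim X\to\infty$.
\end{corollary}

Large radii are handled by the next theorem. For a fixed $X$ it is classical that the norm in it decays exponentially. The point here is that the constants are absolute.

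\begin{thm}\label{thm:large}
There are absolute constants $C,c>0$ such that for all $X$, all $r>0$ and all $f\in L^2(X)$,
\[
\|\mB_rf\|_2\le Ce^{-c\sqrt r}\|f\|_2.
\]
\end{thm}

For the remaining radii we work with multiplier symbols. These are Weyl group invariant functions of a spectral parameter $\lambda$, and the symbol of $-\Delta$ is $\Lambda=|\lambda|^2+|\rho|^2$, see Section \ref{sec:not}. Throughout the paper we write
\[
z=z(r,\lambda)=\frac{r^2\Lambda}d,
\]
so that $\mG_r$ has symbol $e^{-z/2}$. We use the following version of the transference principle from \cite{CW}. It allows symbols which are not dilates of a single function.

\begin{thm}\label{thm:transf}
Let $\mA_r$, $0<r\le R$, be multiplier operators on $X$ whose symbols $a_r(\lambda)$ are continuously differentiable in $r$. Suppose that for some $M>0$ and all $r,\lambda$,
\begin{equation}\label{eq:hyp}
|a_r(\lambda)|\le M\min\{z,z^{-3}\},\qquad |r\partial_ra_r(\lambda)|\le M(1+z).
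\end{equation}
Then, with an absolute constant $C$,
\[
\|\mA_*\|_{L^2(X)}\le CM^{3/4}\sup_{r,\lambda}|a_r(\lambda)|^{1/4}.
\]
\end{thm}

The supremum on the right will be small because of two concentration effects. The volume of a ball lies in a thin shell, and on each sphere the Jacobian $J$ of the exponential map is close to a constant. Below, $|x|$ is the distance from $x$ to the base point $o$, $B_r=B(o,r)$, and $\E_\theta$ is the uniform average over unit tangent vectors $\theta$ at $o$.

\begin{proposition}[Thin-shell type bounds]\label{prop:shell}
For all $r>0$ and $l\in\N$,
\begin{gather}
d\le\frac{rV'(r)}{V(r)}\le d+\min\Big\{\frac{r^2}3,\,r\sqrt d\Big\},\label{eq:growth}\\
\frac1{V(r)}\int_{B_r}(r^2-|x|^2)^l\dd x\le C_l\Big(\frac{r^2}d\Big)^l.\label{eq:shell}
\end{gather}
The function $j(r,\theta)=e^{-r^2/6}J(r\theta)$ takes values in $(0,1]$ and satisfies
\begin{equation}\label{eq:jac}
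\E_\theta(1-j(r,\theta))\le\frac{r^4}{30d},\qquad \E_\theta|\partial_rj(r,\theta)|\le\frac{r^3}d.
\end{equation}
\end{proposition}

\subsection{Historical context and motivation}

\subsubsection{Euclidean space}
Stein \cite{St82} proved that for each $p>1$ the norms $\|\mB_*\|_{L^p(\R^d)}$ stay bounded as $d\to\infty$; see also \cite{SS}. Bourgain \cite{B86} found a Fourier analytic method which gives the same conclusion on $L^2$ for all symmetric convex bodies. Recently Ciccone and Wr\'obel \cite{CW} showed that $\|(\mB-\mG)_*\|_{L^p(\R^d)}$, with matching variances, decays like a power of $d$. Hence the ball and heat maximal operators have the same limiting norm. The norm of the Euclidean heat maximal operator was then shown to be exactly $p/(p-1)$ in \cite{CHMNW}; see also the related work of Madrid \cite{Ma}.

\subsubsection{Symmetric spaces}
A symmetric space of noncompact type has exponential volume growth, so even the boundedness of $\mB_*$ is not a consequence of the usual covering lemmas. Clerc and Stein \cite{CS} proved that $\|\mB_*\|_{L^p(X)}<\infty$ for $p>1$, and Str\"omberg \cite{Str} proved the weak type $(1,1)$ inequality. Their constants depend on $X$.

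The problem of extending Stein's dimension-free theorem beyond $\R^d$ has been studied for particular families of spaces. Zienkiewicz \cite{Zi} treated the Heisenberg groups. Li and Lohou\'e \cite{LL} bounded the weak type constant of real hyperbolic space by $Cd\log d$. The closest predecessor of Corollary \ref{cor:main} is the theorem of Li \cite{Li}, which gives dimension-free $L^p$ bounds on real and complex hyperbolic spaces. These have rank one. As far as we know, the problem has remained open in higher rank, for example on $SL_n(\R)/SO(n)$, even for $p=2$.

In higher rank $K$ does not act transitively on spheres. The heat kernel is then not a function of the distance, and $\mB_r$ is not a function of $\Delta$. There are no dilations, and Stein's method of rotations is not available. Note also that in \cite{CW} Stein's theorem is an input, used to pass from $L^2$ to $L^p$. On $X$ the corresponding statement is what has to be proved.

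\subsection{Structure of the paper and our methods}

Section \ref{sec:transf} contains the short proof of Theorem \ref{thm:transf}. The formulation follows \cite{CW}, and the argument is that of \cite[Lemma 3]{B86}.

In Section \ref{sec:symb} we fix a parameter $L$, consider radii $r\le L$, and smooth the ball over a shell of relative width $1/(dL)$. Proposition \ref{prop:close} is the counterpart of the central estimate of \cite{CW}: by concentration, the resulting symbol is close to $e^{-z/2}$. In Proposition \ref{prop:decay} we integrate by parts along flats and show that the symbol decays to every order. The only loss is a power of $L$. Proposition \ref{prop:der} controls the derivative in $r$ by an argument in the spirit of the Maurey--Pisier inequality \cite{Pi}.

Theorem \ref{thm:large} is proved in Section \ref{sec:large}. Treating large balls by spectral estimates goes back to \cite{CS}. For $r\gtrsim d$ we use Howe's device of restricting to a copy of $SL_2(\R)$. For smaller $r$ we use a quantitative form of the convexity of Busemann functions, related to the self-concordance estimates in \cite{HNW}.

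In Section \ref{sec:main} we first prove a preliminary $L^q$ bound of size $L^{C_q}\log d$ for every $q>1$. This replaces Stein's theorem in the interpolation. When $L$ is a small power of $d$, the loss is absorbed by the gain on $L^2$.

Section \ref{sec:rem} has some concluding remarks. Appendix \ref{sec:app} contains the auxiliary geometric lemmas and the proof of Proposition \ref{prop:shell}. The classification of symmetric spaces is not used.

\subsection{Notation}\label{sec:not}
The standard facts recalled here can be found in \cite{He1,He2,He3}.
\begin{enumerate}
\item We write $P\lesssim Q$ if $P\le CQ$ with an absolute constant $C$. Subscripts list the parameters on which $C$ may depend. No implicit constant depends on $X$, $d$ or $L$.

\item $G$ is the identity component of the isometry group of $X$, and $K$ is the stabilizer of $o$. Let $\fg=\fk\oplus\fp$ be the Cartan decomposition and $\vartheta$ the Cartan involution. We use the inner product $\langle Y,Z\rangle=-\frac12\tr(\ad Y\ad\vartheta Z)$ on $\fg$, identify $T_oX$ with $\fp$, and put $\Exp v=\exp(v)o$.

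\item Fix a maximal abelian subspace $\fa\subset\fp$ and identify it with its dual. The positive restricted roots $\alpha$ have multiplicities $m_\alpha$, and $2\rho=\sum_{\alpha>0}m_\alpha\alpha$. Every $v\in\fp$ is $\Ad(K)$-conjugate to a vector in the closed positive chamber of $\fa$, and $\rho$ lies in this chamber.

\item For $v\in\fp$ the operator $\ad v$ is symmetric and interchanges $\fk$ and $\fp$. The Jacobi operator $R_v=(\ad v)^2|_\fp$ has eigenvalues $\sigma_1(v)^2,\dots,\sigma_d(v)^2$, where $\sigma_i(v)\ge0$. For $v\in\fa$ the $\sigma_i(v)$ are the numbers $|\langle\alpha,v\rangle|$, each repeated $m_\alpha$ times, together with zeros. By our normalization,
\begin{equation}\label{eq:einstein}
\sum_i\sigma_i(v)^2=|v|^2,\qquad d^{-1/2}|v|\le\|\ad v\|=\max_i\sigma_i(v)\le|v|.
\end{equation}
The Jacobian of $\Exp$ is $J(v)=\prod_i\sinh\sigma_i(v)/\sigma_i(v)$. Along a geodesic $g\Exp(sv)$ we identify tangent spaces with $\fp$ by means of the isometries $g\exp(sv)$. We call this a parallel frame. In such a frame the curvature tensor is constant.

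\item By the Iwasawa decomposition, each $x\in X$ is uniquely of the form $n\Exp H$, with $n$ in the nilpotent group $N$ and $H\in\fa$. We put $A(x)=H$. In these coordinates $\mathrm dx=e^{-2\langle\rho,H\rangle}\dd n\dd H$. The spherical functions
\[
\varphi_\lambda(x)=\int_Ke^{\langle i\lambda+\rho,A(kx)\rangle}\dd k,\qquad\lambda\in\fa,
\]
satisfy $\Delta\varphi_\lambda=-\Lambda\varphi_\lambda$ and $|\varphi_\lambda|\le\varphi_0\le1=\varphi_\lambda(o)$. Moreover,
\begin{equation}\label{eq:sph}
\int_Ke^{2\langle\rho,A(kx)\rangle}\dd k=1,\qquad
\varphi_0(g^{-1}ho)=\int_Ke^{\langle\rho,A(kgo)+A(kho)\rangle}\dd k .
\end{equation}

\item The Helgason--Fourier transform turns convolution with a $K$-invariant kernel $\chi\in L^1(X)$ into multiplication by a function of $\lambda$, called its symbol. All our kernels are invariant under the geodesic symmetry at $o$, and the symbol is then $\int_X\chi\varphi_\lambda$. The Plancherel measure on $\fa$ is equivalent to Lebesgue measure.
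\end{enumerate}

\section{Transference principle - Proof of Theorem \ref{thm:transf}}\label{sec:transf}

Put $\varepsilon=\sup|a_r(\lambda)|$. Choose a smooth $\eta\ge0$ supported in $[1/2,2]$ with $\sum_{n\in\mathbb Z}\eta(2^{-n}z)=1$ for $z>0$. Let $\mA^n_r$ be the operator with symbol $a^n_r=\eta(2^{-n}z)a_r$. By \eqref{eq:hyp},
\[
|a_r^n|\lesssim(\varepsilon M)^{1/2}\min\{2^{n/2},2^{-3n/2}\},\qquad
|r\partial_ra_r^n|\lesssim M(1+2^n).
\]
Since $\Lambda\ge|\rho|^2>0$, we have $\mA_r^n=0$ for all small $r$. The fundamental theorem of calculus gives
\[
|\mA^n_*f|^2\le2\int_0^R|\mA_r^nf|\,|r\partial_r\mA_r^nf|\frac{\mathrm dr}r .
\]
For each $\lambda$, the function $r\mapsto a_r^n(\lambda)$ is supported in a set of $\mathrm dr/r$-measure at most $\log2$. Integrating over $X$, and using the Cauchy--Schwarz inequality and Plancherel's theorem, we get
\[
\|\mA^n_*f\|_2^2\lesssim\sup|a^n_r|\cdot\sup|r\partial_ra_r^n|\cdot\|f\|_2^2
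\lesssim\varepsilon^{1/2}M^{3/2}2^{-|n|/2}\|f\|_2^2 .
\]
Take square roots and sum over $n$. \qed

\section{Multiplier symbols of smoothed balls}\label{sec:symb}

Fix a smooth non-increasing function $\psi$ which equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. Let $1\le L\le d^{1/4}$. For $0<r\le L$ define
\[
\chi_r(x)=\psi\Big(dL\Big(\frac{|x|^2}{r^2}-1\Big)\Big),\qquad Z_r=\int_X\chi_r,\qquad r_+=r\Big(1+\frac1{dL}\Big)^{1/2}.
\]
Let $\mT_r$ be convolution with $\chi_r/Z_r$, and let $\mu_r$ be its symbol. We have $\mathbf 1_{B_r}\le\chi_r\le\mathbf 1_{B_{r_+}}$. By \eqref{eq:growth}, $sV'(s)/V(s)\le2d$ for $s\le r_+$, so
\begin{equation}\label{eq:Z}
V(r)\le Z_r\le V(r_+)\le e^{1/L}V(r).
\end{equation}
Lemma \ref{lem:lie} gives $|\rho|^2\ge d/24$, and therefore
\begin{equation}\label{eq:rz}
r^2\le24z .
\end{equation}

\subsection{Comparison with the heat symbol}

\begin{proposition}\label{prop:close}
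For $0<r\le L$ and $\lambda\in\fa$ we have $|\mu_r(\lambda)-e^{-z/2}|\lesssim(z+z^2)/d$.
\end{proposition}

\begin{proof}
The operator $\mT_r$ is an average of the operators $\mB_s$ with $s\in[r,r_+]$. For such $s$ we have $|z(s,\lambda)-z|\le z/d$. It is therefore enough to prove the estimate for the symbol
\[
b_r(\lambda)=\frac1{V(r)}\int_{B_r}\varphi_\lambda
\]
of $\mB_r$, for all $r>0$. We may assume that $z\le d$, since otherwise the estimate is trivial.

Put $Y(r)=\E_\theta[\varphi_\lambda(\Exp r\theta)j(r,\theta)]$. Then $|Y|\le1$ and $Y(0)=1$. The divergence theorem, applied to $\nabla\varphi_\lambda$ on $B_r$, reads
\[
r^{d-1}e^{r^2/6}\,\E_\theta\big[j(r,\theta)\,\partial_r\varphi_\lambda(\Exp r\theta)\big]
=-\Lambda\int_0^rs^{d-1}e^{s^2/6}Y(s)\dd s.
\]
Together with \eqref{eq:jac} this gives
\begin{equation}\label{eq:ode}
\Big|Y'(r)+\Lambda\int_0^r\Big(\frac sr\Big)^{d-1}e^{(s^2-r^2)/6}Y(s)\dd s\Big|\le\frac{r^3}d .
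\end{equation}
Applying \eqref{eq:ode} at radii $s\le r$, and using \eqref{eq:rz} and $z\le d$, we find that $|Y'(s)|\le(\Lambda r+r^3)/d\lesssim z/r$. Also $1-e^{(s^2-r^2)/6}\le r(r-s)\lesssim(r-s)z/r$. Hence
\[
|e^{(s^2-r^2)/6}Y(s)-Y(r)|\lesssim(r-s)\frac zr,\qquad 0\le s\le r.
\]
We insert this into \eqref{eq:ode}. Since $\int_0^r(s/r)^{d-1}(r-s)\dd s\le r^2/d^2$ and $\Lambda\gtrsim d$, we obtain
\[
\Big|Y'(r)+\frac{\Lambda r}dY(r)\Big|\lesssim\frac{\Lambda zr}{d^2}+\frac{r^3}d\lesssim\frac{\Lambda^2r^3}{d^3}.
\]
The same bound holds at every smaller radius. Integrating this linear differential inequality gives
\[
|Y(s)-e^{-\Lambda s^2/(2d)}|\lesssim z^2/d,\qquad s\le r.
\]

The mean of $\varphi_\lambda$ over the geodesic sphere of radius $s$ is $y(s)=Y(s)/\E_\theta j(s,\theta)$. Since $|y|\le1$, estimates \eqref{eq:jac} and \eqref{eq:rz} give $|y(s)-Y(s)|\le s^4/d\lesssim z^2/d$. Finally, $b_r(\lambda)$ is the mean of $y(|x|)$ over $B_r$. By the thin-shell bound \eqref{eq:shell},
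\[
|b_r(\lambda)-e^{-z/2}|\lesssim\frac{z^2}d+\frac\Lambda d\cdot\frac1{V(r)}\int_{B_r}(r^2-|x|^2)\dd x\lesssim\frac{z^2+z}d.\qedhere
\]
\end{proof}

\subsection{Decay of arbitrary order}

\begin{proposition}\label{prop:decay}
For $k\in\N$, $0<r\le L$ and $\lambda\in\fa$ we have $|\mu_r(\lambda)|\lesssim_k(L^4/z)^k$.
\end{proposition}

\begin{proof}
Put $t=r^2/d\le1$. We may assume that $z\ge L^4$. By Lemma \ref{lem:lie}, $t|\rho|^2\le L^2/4$, so $t|\lambda|^2\ge z/2$. It therefore suffices to show that for every $k$,
\begin{equation}\label{eq:decaygoal}
|\lambda|^k|\mu_r(\lambda)|\lesssim_k(L^2t^{-1/2})^k.
\end{equation}

Let $u=\lambda/|\lambda|$ and define a vector field $D$ on $X$ by
\[
Df(n\Exp H)=\frac{\mathrm d}{\mathrm ds}\Big|_{s=0}f(n\Exp(H+su)).
\]
Its integral curves are geodesics of unit speed. For compactly supported Lipschitz functions $f$ we have
\begin{equation}\label{eq:ibp}
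\int_XDf=2\langle\rho,u\rangle\int_Xf.
\end{equation}
Since $\chi_r$ is $K$-invariant, $Z_r\mu_r(\lambda)=\int_X\chi_re^{\langle i\lambda+\rho,A\rangle}$. Applying \eqref{eq:ibp} $k$ times, we get
\[
\langle\rho-i\lambda,u\rangle^kZ_r\mu_r(\lambda)=\int_X(D^k\chi_r)\,e^{\langle i\lambda+\rho,A\rangle}.
\]
Here $|\langle\rho-i\lambda,u\rangle|\ge|\lambda|$. By \eqref{eq:sph}, the integral of $e^{2\langle\rho,A\rangle}$ over $B_{r_+}$ equals $V(r_+)$. So, by Cauchy--Schwarz and \eqref{eq:Z}, estimate \eqref{eq:decaygoal} follows from
\begin{equation}\label{eq:Dk}
\|D^k\chi_r\|_2\lesssim_k(L^2t^{-1/2})^kV(r_+)^{1/2}.
\end{equation}

Let $F(x)=|x|^2$, so that $\chi_r=\psi(L(F-r^2)/t)$. By the chain rule, $|D^k\chi_r|$ is at most a constant depending on $k$ times a sum of products
\begin{equation}\label{eq:prod}
\mathbf 1_{B_{r_+}}\prod_i\frac{L|D^{n_i}F|}t,\qquad n_i\ge1,\quad\sum_in_i=k.
\end{equation}
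For $n\ge2$, Lemma \ref{lem:dist} gives $|D^nF|\lesssim_nL^{2n-2}$ on $B_{r_+}$. Since $t\le1$, a factor with $n_i\ge2$ is $\lesssim_k(L^2t^{-1/2})^{n_i}$.

The factors with $n_i=1$ obey this bound only on average, and here the thin shell enters again. Put $w=\max\{r_+^2-F,0\}$. We claim that for all integers $m,l\ge0$,
\begin{equation}\label{eq:Iml}
I_{m,l}:=\int_{B_{r_+}}(DF)^{2m}w^l\lesssim_{m,l}L^{2m}t^{m+l}V(r_+).
\end{equation}
For $m=0$ this follows from \eqref{eq:shell}. For $m\ge1$ we apply \eqref{eq:ibp} to $(DF)^{2m-1}w^{l+1}$. Using $|D^2F|\lesssim L^2$ and $2|\rho|\le\sqrt d$, we find
\begin{align*}
(l+1)I_{m,l}&\le C_mL^2I_{m-1,l+1}+\sqrt d\int_X|DF|^{2m-1}w^{l+1}\\
&\le C_mL^2I_{m-1,l+1}+\tfrac12I_{m,l}+\tfrac d2I_{m-1,l+2}.
\end{align*}
Since $dt=r^2\le L^2$, claim \eqref{eq:Iml} follows by induction on $m$.

Taking $l=0$, we see that the norm of $(L|DF|/t)^m$ in $L^2(B_{r_+})$ is $\lesssim_m(L^2t^{-1/2})^mV(r_+)^{1/2}$. Thus every product \eqref{eq:prod} satisfies the bound in \eqref{eq:Dk}.
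\end{proof}

\subsection{The derivative with respect to the radius}

\begin{proposition}\label{prop:der}
Let $1<q\le2$ and $0<r\le L$. For smooth $f$ with $f,|\nabla f|\in L^q(X)$,
\begin{equation}\label{eq:der}
\|r\partial_r\mT_rf\|_q\le\frac{2r}{\sqrt d}\|\nabla f\|_q+r^2\|f\|_q .
\end{equation}
Consequently $|r\partial_r\mu_r(\lambda)|\lesssim1+z$ for all $\lambda\in\fa$.
\end{proposition}

\begin{proof}
We regard $f$ as a right $K$-invariant function on $G$. Then
\[
\mT_rf(g)=\int_\fp f(g\exp rv)\,\omega_r(v)\dd v,
\]
where $\omega_r$ is the probability density proportional to $\psi(dL(|v|^2-1))J(rv)$. It is supported in $\{|v|^2\le2\}$. On this set $0\le r\partial_r\log J(rv)\le r^2$ by \eqref{eq:Theta}, so $|r\partial_r\omega_r|\le r^2\omega_r$. The term in which the derivative falls on $\omega_r$ therefore has norm at most $r^2\|f\|_q$.

The other term is $r\int(vf)(g\exp rv)\,\omega_r(v)\dd v$, where $v$ acts as a left-invariant vector field. By Jensen's inequality and the unimodularity of $G$, the $q$-th power of its norm is at most
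\[
r^q\int_G\int_\fp|(vf)(g)|^q\,\omega_r(v)\dd v\dd g .
\]
For fixed $g$, the map $v\mapsto(vf)(g)$ is a linear functional of norm $|\nabla f(go)|$. By \eqref{eq:jac} and $L^4\le d$, the density $\omega_r$ is at most twice its spherical mean. That mean is a radial probability density on $\{|v|^2\le2\}$. Hence $\int|(vf)(g)|^2\omega_r(v)\dd v\le4|\nabla f(go)|^2/d$, and \eqref{eq:der} follows because $q\le2$.

Taking $q=2$ and using Plancherel's theorem and continuity in $\lambda$, we get $|r\partial_r\mu_r|\le2\sqrt z+r^2$. This is $\lesssim1+z$ by \eqref{eq:rz}.
\end{proof}

\section{Large radii - Proof of Theorem \ref{thm:large}}\label{sec:large}

Let $\nu_r$ be the probability measure on $\{v\in\fp:|v|\le r\}$ with density $J/V(r)$. Since $|\varphi_\lambda|\le\varphi_0$, the norm of $\mB_r$ on $L^2(X)$ is at most
\[
b_r(0)=\int\varphi_0(\Exp v)\dd\nu_r(v).
\]
We begin with an estimate which is effective for very large $r$.

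\begin{lemma}\label{lem:sl2}
For all $r>0$ we have $b_r(0)\lesssim e^{-r/(8\sqrt d)}$.
\end{lemma}

\begin{proof}
We use the following case of \cite[Theorem 2]{CHH}. Suppose that a unitary representation of a connected semisimple Lie group with finite center is weakly contained in the regular representation. Then its matrix coefficients between unit vectors fixed by a maximal compact subgroup are bounded in modulus by the function $\varphi_0$ of that group.

We have $\varphi_0(go)=\langle\pi(g)e,e\rangle$, where $\pi$ is the quasi-regular representation associated with a minimal parabolic subgroup and $e$ is its $K$-fixed unit vector. This subgroup is amenable, so $\pi$ is weakly contained in the regular representation. The same then holds for the restriction of $\pi$ to any closed subgroup.

Let $H$ lie in the closed positive chamber, and choose a root $\alpha$ with $\langle\alpha,H\rangle=\|\ad H\|$. A root vector $E$ for $\alpha$ and the vector $\vartheta E$ generate a copy of $\mathfrak{sl}_2(\R)$ containing $\R\alpha$. Let $G_\alpha$ be the corresponding closed connected subgroup. It has finite center, and $K\cap G_\alpha$ is a maximal compact subgroup of it. Write $H=H_0+H_1$ with $H_0\perp\alpha$ and $H_1\in\R\alpha$. Since $\exp H_0$ commutes with $G_\alpha$, the vector $\pi(\exp H_0)e$ is fixed by $K\cap G_\alpha$. The quoted theorem and the classical bound for $\varphi_0$ on $SL_2(\R)$ give
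\[
\varphi_0(\Exp H)=\langle\pi(\exp H_1)\pi(\exp H_0)e,e\rangle\lesssim(1+\langle\alpha,H\rangle)e^{-\langle\alpha,H\rangle/2}.
\]
By \eqref{eq:einstein}, it follows that $\varphi_0(x)\lesssim e^{-|x|/(4\sqrt d)}$ for all $x\in X$. This handles the region $|v|\ge r/2$.

The function $\log(\sinh\sigma/\sigma)$ is convex and vanishes at $0$. Hence $J((s+r/2)\theta)\ge J(s\theta)J(r\theta/2)$ for $s\ge0$. Polar coordinates and \eqref{eq:einstein} now give
\[
\nu_r\{|v|\le r/2\}=\frac{V(r/2)}{V(r)}\le\frac1{\min_\theta J(r\theta/2)}\lesssim e^{-r/(4\sqrt d)}.\qedhere
\]
\end{proof}

For smaller radii we need two more lemmas.

\begin{lemma}\label{lem:buse}
There is an orthogonal projection $P$ on $\fp$, of rank at least $d/48$, such that for all $r>0$,
\[
b_r(0)\le\int\exp\Big(-\frac{|Pv|^2}{768(1+r)}\Big)\dd\nu_r(v).
\]
\end{lemma}

\begin{proof}
Let $\beta(x)=-2\langle\rho,A(x)\rangle$. This is $2|\rho|$ times a Busemann function. It vanishes at $o$, where its gradient is $-2\rho$ and its Hessian is $R_{2\rho}^{1/2}$. The group $N\exp\fa$ acts transitively on $X$ and changes $\beta$ only by additive constants. So at every point the Hessian of $\beta$ is the square root of the Jacobi operator of $\nabla\beta$. By Lemma \ref{lem:lie}, its norm is at most $2$.

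Fix $v$ with $|v|\le r$. Put $h(s)=\beta(\Exp sv)$, and let $\xi(s)\in\fp$ represent $\nabla\beta(\Exp sv)$ in the parallel frame. Then $\xi'=R_\xi^{1/2}v$, and therefore
\[
|\xi'|^2=\langle R_\xi v,v\rangle=|[\xi,v]|^2,\qquad
h''=\langle R_\xi^{1/2}v,v\rangle\ge\tfrac12|[\xi,v]|^2 .
\]
By \eqref{eq:einstein}, $|[\xi,v]'|\le r|\xi'|=r|[\xi,v]|$. Gronwall's inequality gives $|[\xi(s),v]|\ge e^{-r|s|}|[2\rho,v]|$. Thus $h''(s)\ge\frac14|[2\rho,v]|^2$ for $|s|\le\frac1{4(1+r)}$, and $h''\ge0$ everywhere. It follows that
\[
h(\tfrac12)+h(-\tfrac12)=\int_{-1/2}^{1/2}(\tfrac12-|s|)h''(s)\dd s\ge\frac{\langle R_{2\rho}v,v\rangle}{32(1+r)}.
\]
We apply the second identity in \eqref{eq:sph} to the group elements $\exp(-v/2)$ and $\exp(v/2)$. Since $\nu_r$ is $\Ad(K)$-invariant, we obtain
\[
b_r(0)=\int e^{-\frac12\left(\beta(\Exp(v/2))+\beta(\Exp(-v/2))\right)}\dd\nu_r(v)
\le\int\exp\Big(-\frac{\langle R_{2\rho}v,v\rangle}{64(1+r)}\Big)\dd\nu_r(v).
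\]
By Lemma \ref{lem:lie}, the eigenvalues of $R_{2\rho}$ lie in $[0,4]$, and their sum is $|2\rho|^2\ge d/6$. So at least $d/48$ of them are at least $1/12$. Let $P$ be the corresponding spectral projection.
\end{proof}

\begin{lemma}\label{lem:small}
Let $P$ be an orthogonal projection on $\fp$ of rank $m$. For all $r,\delta>0$,
\[
\nu_r\{|Pv|\le\delta\}\le2^{-m}\,\frac{V(\sqrt{r^2+4\delta^2})}{V(r)}.
\]
\end{lemma}

\begin{proof}
The function $2\log J(v)$ is the trace of the convex function $\log(\sinh\sigma/\sigma)$ evaluated at the symmetric operator $\ad v$. Hence $\log J$ and $J$ are convex on $\fp$. For $y\in\ker P$ and $w\in P\fp$, the function $s\mapsto J(y+sw)+J(y-sw)$ is thus non-decreasing on $[0,\infty)$. Consequently
\[
\int_{w\in P\fp,\,|w|\le\delta}J(y+w)\dd w\le2^{-m}\int_{w\in P\fp,\,|w|\le2\delta}J(y+w)\dd w .
\]
Integrate this over $y\in\ker P$ with $|y|\le r$.
\end{proof}

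\subsection{Proof of Theorem \ref{thm:large}}
Put $C_0=10^7$. For $r\le C_0$ we use $b_r(0)\le1$. For $r\ge d/C_0$ we have $r/\sqrt d\ge\sqrt{r/C_0}$, and Lemma \ref{lem:sl2} gives the result.

Suppose that $C_0\le r\le d/C_0$. Let $\delta=r^{3/4}$ and $r_1=\sqrt{r^2+4\delta^2}$. Then $r_1\le3r$ and $\log(r_1/r)\le2r^{-1/2}$. By \eqref{eq:growth},
\[
\log\frac{V(r_1)}{V(r)}\le\frac2{\sqrt r}\big(d+3r\sqrt d\big)\le\frac{8d}{\sqrt{C_0}}.
\]
Let $P$ be the projection from Lemma \ref{lem:buse}. Lemma \ref{lem:small} gives
\[
\nu_r\{|Pv|\le\delta\}\le2^{-d/48}e^{8d/\sqrt{C_0}}\le e^{-d/100}.
\]
Hence $b_r(0)\le e^{-d/100}+e^{-\sqrt r/1536}$. Since $d\ge\sqrt r$, this completes the proof. \qed

\section{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:main}}\label{sec:main}

Recall that $\mT_r$ is defined for $0<r\le L$. Maximal operators involving $\mT$ refer to this range of radii. We first prove a bound which still depends on $d$, but only mildly.

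\begin{proposition}\label{prop:crude}
For every $q\in(1,2]$ there is $C_q$ such that
\[
\|\mT_*\|_{L^q(X)}\le C_qL^{C_q}\log d,\qquad 1\le L\le d^{1/4}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: radii $r\le1/(2d)$.} By \eqref{eq:Z}, for these radii $|\mT_rf|\le e\,M_0f$, where $M_0f=\sup_{s\le1/d}\mB_s|f|$.

Fix $y\in X$. Let $f_y$ be the function on $T_yX\cong\R^d$ which equals $|f|\circ\exp_y$ on $\{|v|\le1+1/d\}$ and vanishes elsewhere. On this set $1\le J\le2$. The map $\exp_y$ does not decrease distances, and $V(s)$ is at least the volume of a Euclidean ball of radius $s$. So for $|v|\le1$, the value $M_0f(\exp_yv)$ is at most twice the Euclidean maximal function of $f_y$ at $v$. Stein's theorem \cite{St82,SS} states that $\sup_d\|\mB_*\|_{L^q(\R^d)}<\infty$. It yields
\[
\int_{B(y,1)}(M_0f)^q\lesssim_q\int_{B(y,1+1/d)}|f|^q.
\]
We integrate in $y$. Since $V(1+1/d)\lesssim V(1)$ by \eqref{eq:growth}, we get $\|M_0f\|_q\lesssim_q\|f\|_q$.

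\emph{Step 2: one dyadic interval.} Let $[r_0,2r_0]\subset(0,L]$ and $t=r_0^2/d\le1$. Put $\gamma=2(q-1)/q\in(0,1]$, and choose $k=k(q)\in\N$ with $k\gamma(q-1)\ge1$. Write $H_n=e^{4^{-n}t\Delta}$ and define
\[
\Pi_0=I-(I-H_0)^k,\qquad \Pi_n=(I-H_{n-1})^k-(I-H_n)^k,\quad n\ge1 .
\]
Then $f=\sum_{n\ge0}\Pi_nf$ in $L^q$, so $\mT_rf=\sum_n\mT_r\Pi_nf$ pointwise for every $r$. Since $H_{n-1}=H_n^4$, each $\Pi_n$ is a polynomial in $H_n$ without constant term. The absolute values of its coefficients add up to at most $2^{k+1}$. Lemma \ref{lem:grad} and \eqref{eq:der} therefore give
\begin{equation}\label{eq:piece1}
\|r\partial_r\mT_r\Pi_nf\|_q\lesssim_qL^22^n\|f\|_q,\qquad r\in[r_0,2r_0].
\end{equation}

For $n\ge1$ and $r\in[r_0,2r_0]$, the symbol of $\Pi_n$ lies between $0$ and $(4^{1-n}t\Lambda)^k\le(4^{1-n}z)^k$. By Proposition \ref{prop:decay}, the norm of $\mT_r\Pi_n$ on $L^2$ is $\lesssim_kL^{4k}4^{-nk}$. This also holds, trivially, for $n=0$. The norm of $\mT_r\Pi_n$ on $L^1$ is at most $2^{k+1}$. The Riesz--Thorin theorem gives
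\begin{equation}\label{eq:piece2}
\|\mT_r\Pi_nf\|_q\lesssim_qL^{4k}4^{-nk\gamma}\|f\|_q .
\end{equation}
Now apply the inequality
\[
\sup_{[r_0,2r_0]}|g|^q\le|g(r_0)|^q+q\int_{r_0}^{2r_0}|g(r)|^{q-1}|g'(r)|\dd r
\]
to $g(r)=\mT_r\Pi_nf(x)$ and integrate in $x$. By H\"older's inequality, \eqref{eq:piece1}, \eqref{eq:piece2} and the choice of $k$,
\[
\Big\|\sup_{r_0\le r\le2r_0}|\mT_r\Pi_nf|\Big\|_q^q\lesssim_qL^{4kq}\,4^{-n}2^n\|f\|_q^q .
\]
Taking $q$-th roots and summing over $n$, we see that the interval $[r_0,2r_0]$ contributes $\lesssim_qL^{4k}\|f\|_q$. Finally, $[1/(2d),L]$ is covered by $O(\log d)$ such intervals.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Put $a_r=\mu_r-e^{-z/2}$ for $0<r\le L$. By Propositions \ref{prop:close}, \ref{prop:decay} and \ref{prop:der}, hypothesis \eqref{eq:hyp} holds with $M\lesssim L^{12}$, and
\[
|a_r(\lambda)|\lesssim\min\Big\{\frac{z+z^2}d,\frac{L^4}z\Big\}\lesssim L^4d^{-1/3}.
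\]
Theorem \ref{thm:transf} gives
\begin{equation}\label{eq:L2}
\|(\mT-\mG)_*\|_{L^2(X)}\lesssim L^{10}d^{-1/12}.
\end{equation}
The same operator has norm at most $2$ on $L^\infty$. By Proposition \ref{prop:crude} and \eqref{eq:doob}, it has norm $\lesssim_qL^{C_q}\log d$ on $L^q$ for $1<q<2$. We apply the Marcinkiewicz interpolation theorem. For every $p\in(1,\infty)$ it gives $C_p',\gamma_p>0$, independent of $L$ and $X$, such that
\[
\|(\mT-\mG)_*\|_{L^p(X)}\lesssim_pL^{C_p'}d^{-\gamma_p}\log d .
\]

Fix $p$ and put $q=\sqrt p$. We take $L=d^{\eta}$, where $\eta=\eta(p)\in(0,1/4]$ is so small that $\eta C_p'\le\gamma_p/4$ and $\eta C_q'\le\gamma_q/4$. Using \eqref{eq:doob} once more, we obtain
\begin{equation}\label{eq:TG}
\|(\mT-\mG)_*\|_{L^p(X)}\lesssim_pd^{-\gamma_p/2},\qquad \|\mT_*\|_{L^p(X)}+\|\mT_*\|_{L^q(X)}\lesssim_p1.
\end{equation}

Next we remove the smoothing. Let $\mathcal U_r$ be convolution with $(\chi_r-\mathbf 1_{B_r})/V(r)$. By \eqref{eq:Z}, this kernel has integral at most $2/L$ and lies between $0$ and $e\chi_r/Z_r$. We have $\mB_r-\mT_r=(Z_r/V(r)-1)\mT_r-\mathcal U_r$. H\"older's inequality gives
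\[
|\mB_rf-\mT_rf|\le\frac2L\,\mT_r|f|+\Big(\frac2L\Big)^{1-1/q}\big(e\,\mT_r|f|^q\big)^{1/q}.
\]
Since $p/q=q$, it follows from \eqref{eq:TG} that
\begin{equation}\label{eq:smallr}
\Big\|\sup_{r\le L}|\mB_rf-\mG_rf|\Big\|_p\lesssim_p\big(d^{-\gamma_p/2}+L^{-1+1/q}\big)\|f\|_p .
\end{equation}

For $r\ge L$ we estimate the two operators separately. Define radii $r_i$ by $V(r_i)=2^iV(L)$, $i\ge0$. Then $\sup_{r\ge L}|\mB_rf|\le2\sum_i\mB_{r_i}|f|$. By \eqref{eq:growth}, $V'/V\le2d$ on $[1,\infty)$, so every interval of length one contains $O(d)$ of the $r_i$. Each $\mB_r$ is a contraction on $L^1$ and on $L^\infty$. Interpolating with Theorem \ref{thm:large}, we find $c_p>0$ such that
\begin{equation}\label{eq:larger}
\Big\|\sup_{r\ge L}|\mB_rf|\Big\|_p\lesssim d\sum_{n\ge\lfloor L\rfloor}e^{-c_p\sqrt n}\|f\|_p\lesssim_pd^{-1}\|f\|_p .
\end{equation}
In the last step we used $L=d^\eta$.

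By \eqref{eq:rz}, the norm of $\mG_L$ on $L^2$ is at most $e^{-L^2/48}$. The semigroup property, \eqref{eq:doob} and interpolation give
\[
\Big\|\sup_{r\ge L}|\mG_rf|\Big\|_p\le\frac p{p-1}\|\mG_Lf\|_p\lesssim_pd^{-1}\|f\|_p .
\]
Together with \eqref{eq:smallr} and \eqref{eq:larger}, this proves the theorem. \qed

\subsection{Proof of Corollary \ref{cor:main}}
The upper bound follows from Theorem \ref{thm:main} and \eqref{eq:doob}.

For the lower bound, take $f\in C_c(\fp)$ and define $f_\varepsilon(\Exp\varepsilon v)=f(v)$. As $\varepsilon\to0$, we have $\varepsilon^{-d}\|f_\varepsilon\|_p^p\to\|f\|_p^p$. Also, $\mB_{\varepsilon r}f_\varepsilon(\Exp\varepsilon v)$ tends to the mean of $f$ over the Euclidean ball with center $v$ and radius $r$. Fatou's lemma gives $\|\mB_*\|_{L^p(X)}\ge\|\mB_*\|_{L^p(\R^d)}$. On nonnegative functions, the Euclidean ball maximal operator dominates the Euclidean heat maximal operator. The norm of the latter on $L^p(\R^d)$ equals $p/(p-1)$ by \cite{CHMNW}. \qed

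\section{Concluding remarks}\label{sec:rem}

If $X$ is reducible, then the metric may be rescaled by different constants on its irreducible factors. Our proof does not cover these metrics. It uses that $\tr R_v$ is constant on spheres, and without this \eqref{eq:jac} can fail. Symmetric spaces of compact type are not covered either. They need not have a spectral gap of order $d$, so large radii require a different argument.

\begin{Que}
Fix $p\in(1,\infty)$. Is $\|\mB_*\|_{L^p(X)}$ bounded uniformly over all simply connected Riemannian symmetric spaces $X$, with arbitrary invariant metrics?
\end{Que}

\appendix

\section{Auxiliary lemmas on curvature and volume}\label{sec:app}

\begin{lemma}\label{lem:lie}
We have
\[
\E_\theta\sum_i\sigma_i(\theta)^4\le\frac6d,\qquad \frac d{24}\le|\rho|^2\le\frac d4,\qquad\|\ad(2\rho)\|\le2 .
\]
\end{lemma}

\begin{proof}
Let $(X_i)$ and $(Y_l)$ be orthonormal bases of $\fp$ and $\fk$. Put $S_i=\ad X_i$ and $W=\sum_iS_i^2$. The Casimir element of the Killing form acts on $\fg$ as the identity. In our normalization this says that $W-\sum_l(\ad Y_l)^2=2I$. The operators $\ad Y_l$ are skew-symmetric, so $0\le W\le2I$. Since $\tr W=2d$, we get $\tr W^2\le4d$.

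Let $v$ be a standard Gaussian vector in $\fp$. By Wick's formula and the inequality $\tr(S_iS_lS_iS_l)\le\tr(S_i^2S_l^2)$,
\[
2\,\E\sum_i\sigma_i(v)^4=\E\tr(\ad v)^4=\sum_{i,l}\big(2\tr(S_i^2S_l^2)+\tr(S_iS_lS_iS_l)\big)\le3\tr W^2\le12d.
\]
Dividing by $\E|v|^4=d(d+2)$ gives the first claim.

If a unit vector $\theta$ is conjugate to $H$ in the closed positive chamber, then $\sum_i\sigma_i(\theta)=\langle2\rho,H\rangle\le2|\rho|$. By H\"older's inequality,
\[
1=\Big(\sum_i\sigma_i(\theta)^2\Big)^3\le\Big(\sum_i\sigma_i(\theta)\Big)^2\sum_i\sigma_i(\theta)^4\le4|\rho|^2\sum_i\sigma_i(\theta)^4 .
\]
Averaging over $\theta$ gives $|\rho|^2\ge d/24$. For $\theta=\rho/|\rho|$ we get $2|\rho|=\sum_i\sigma_i(\theta)\le\sqrt d$.

Finally, for roots $\alpha,\alpha'$ the number $2\langle\alpha',\alpha\rangle/|\alpha|^2$ is an integer. Hence $|\langle\alpha',\alpha\rangle|\le2\langle\alpha',\alpha\rangle^2/|\alpha|^2$. We sum this over $\alpha'>0$ with weights $m_{\alpha'}$ and use \eqref{eq:einstein} with $v=\alpha$. The result is $|\langle2\rho,\alpha\rangle|\le2$.
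\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:shell}]
Put $\Theta(v)=\langle v,\nabla\log J(v)\rangle=\sum_i(\sigma_i\coth\sigma_i-1)$, where $\sigma_i=\sigma_i(v)$. The expansion
\begin{equation}\label{eq:pf}
\sigma\coth\sigma=1+\sum_{l\ge1}\frac{2\sigma^2}{\sigma^2+\pi^2l^2}
\end{equation}
shows that $\sigma^2/3-\sigma^4/45\le\sigma\coth\sigma-1\le\sigma^2/3$. Also $0\le\sigma\coth\sigma-1\le\sigma$ for $\sigma\ge0$. By \eqref{eq:einstein},
\begin{equation}\label{eq:Theta}
0\le\Theta(v)\le\min\Big\{\frac{|v|^2}3,\sqrt d\,|v|\Big\},\qquad \frac{|v|^2}3-\Theta(v)\le\frac1{45}\sum_i\sigma_i(v)^4 .
\end{equation}
Since $V(r)=r^d\int_{|v|\le1}J(rv)\dd v$, the quantity $rV'(r)/V(r)-d$ is an average of $\Theta$ over $\{|v|\le r\}$. This gives \eqref{eq:growth}.

In particular $V(s)/V(r)\le(s/r)^d$ for $s\le r$. So the proportion of $B_r$ on which $r^2-|x|^2>ur^2$ is at most $e^{-ud/2}$, and \eqref{eq:shell} follows.

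Finally, $j(0,\theta)=1$, and \eqref{eq:Theta} gives
\[
0\le-\partial_r\log j(r,\theta)\le\frac{r^3}{45}\sum_i\sigma_i(\theta)^4 .
\]
Thus $j\le1$. Both bounds in \eqref{eq:jac} now follow from Lemma \ref{lem:lie} and the inequality $1-j\le-\log j$.
\end{proof}

\begin{lemma}\label{lem:dist}
Let $x(s)$ be a geodesic of unit speed. For every $n\ge2$,
\[
\Big|\frac{\mathrm d^n}{\mathrm ds^n}|x(s)|^2\Big|\lesssim_n(1+|x(s)|)^{2n-2}.
\]
\end{lemma}

\begin{proof}
In a parallel frame, $x'(s)$ is a constant unit vector $u\in\fp$. The gradient of $\frac12|x|^2$ at $x(s)$ is a vector $v(s)\in\fp$ of length $|x(s)|$. By the Jacobi equation, the Hessian of $\frac12|x|^2$ at that point is $\Phi(v)=R_v^{1/2}\coth R_v^{1/2}$. Therefore
\[
\frac{\mathrm d}{\mathrm ds}|x(s)|^2=2\langle v,u\rangle,\qquad v'=\Phi(v)u .
\]
By \eqref{eq:pf}, $\Phi(v)$ is the restriction to $\fp$ of
\[
I+\sum_{l\ge1}2(\ad v)^2(\ad v+i\pi l)^{-1}(\ad v-i\pi l)^{-1}.
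\]
Each resolvent here has norm at most $1/(\pi l)$, and $\|\ad w\|\le|w|$ for $w\in\fp$. We differentiate the series term by term. This shows that, for every $m\ge0$, the $m$-th derivative of $\Phi$ at $v$ has norm $\lesssim_m(1+|v|)^2$ as a multilinear map. The chain rule and induction then give $|v^{(m)}|\lesssim_m(1+|v|)^{2m}$ for $m\ge1$. Take $m=n-1$.
\end{proof}

The last lemma is a known consequence of the Bakry--\'Emery calculus \cite{BGL}. We include the argument to show that the constant does not depend on $d$.

\begin{lemma}\label{lem:grad}
For $1<q\le2$ and $0<t\le1$ we have $\|\nabla e^{t\Delta}f\|_q\lesssim_qt^{-1/2}\|f\|_q$.
\end{lemma}

\begin{proof}
It suffices to consider nonzero $f\ge0$ in $C_c^\infty(X)$. Put $g=e^{(t-s)\Delta}f$ for $0<s<t$. The Ricci curvature is $-1$, so $|\nabla e^{t\Delta}f|\le e^s\,e^{s\Delta}|\nabla g|$, see \cite[Chapter 3]{BGL}. By the inequalities of Cauchy--Schwarz and Jensen,
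\[
|\nabla e^{t\Delta}f|^2\le e^2\,(e^{t\Delta}f)^{2-q}\,e^{s\Delta}(g^{q-2}|\nabla g|^2)
=\frac{e^2}{q(q-1)}\,(e^{t\Delta}f)^{2-q}\,\partial_s\big(e^{s\Delta}(g^q)\big).
\]
We integrate over $0<s<t$ and use Jensen's inequality again. This gives $t|\nabla e^{t\Delta}f|^2\lesssim_q(e^{t\Delta}(f^q))^{2/q}$. Raise both sides to the power $q/2$ and integrate over $X$.
\end{proof}

\end{document}
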